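\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H}
\newcommand{\sv}[1]{\|#1\|_{\Z}}
\newcommand{\fvz}{\mathrm{FV}_{\Z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tors}{Tors}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{Remark}
\newtheorem{step}{Step}

\begin{document}

\title[Integral simplicial volume of $3$-manifolds]{Integral simplicial volume, complexity and presentation length of $3$-manifolds}
\author{Claude}
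\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complexity of a closed oriented $3$-manifold is at most exponential in its integral simplicial volume, and that this is optimal. More precisely, we determine the integral simplicial volume of every such manifold up to a universal factor: it is comparable with the length of the shortest presentation of the fundamental group, and with the size of the smallest description of the manifold as a Dehn filling with slopes written in binary. We deduce that the integral filling volume of a pseudo-Anosov map is comparable with the logarithm of its stretch factor.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $M$ denotes a closed, connected and oriented $3$-manifold. There are two natural ways to count the simplices needed to build $M$. The \emph{$\Delta$-complexity} $\Delta(M)$ is the least number of tetrahedra in a triangulation of $M$, where faces of a single tetrahedron may be glued to each other. The \emph{integral simplicial volume} $\sv M$ is the least $\ell^1$-norm of an integral singular cycle representing the fundamental class $[M]$. Barycentric subdivision turns a triangulation into a cycle, so $\sv M\le 24\,\Delta(M)$. We determine how far this inequality can be from an equality.

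We write $x\lesssim y$ if $x\le Cy$ for a universal constant $C$, and $x\asymp y$ if $x\lesssim y\lesssim x$. Logarithms are in base $2$.

\subsection*{The gap between $\Delta$-complexity and integral simplicial volume}
Bertolotti and Frigerio \cite[Theorem 1]{BF} proved that $\Delta(M)/\sv M$ is unbounded. Their examples are the mapping tori of the powers of a Dehn twist of the torus, and their estimates give an exponential gap when the exponent is a power of $4$. Bertolotti and Had\v ziosmanovi\'c \cite{BH} later showed that the ratio is also unbounded among Anosov torus bundles. In the other direction, only finitely many $3$-manifolds share a given integral simplicial volume \cite[Proposition 5.3]{Loeh}, as a consequence of Liu's finiteness theorem for degree-one maps \cite{LiuDeg}. Hence $\Delta(M)$ is bounded by some function of $\sv M$, but to our knowledge no estimate for this function was available. We prove the following:

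\begin{thmi}\label{gap}
There is a constant $C$ such that every closed oriented $3$-manifold satisfies
\[
\tfrac1{24}\sv M\le\Delta(M)\le 2^{C\sv M}.
\]
Every behaviour between these bounds occurs: for all integers $1\le a\le b\le 2^a$ there is a lens space $L$ with $\sv L\asymp a$ and $\Delta(L)\asymp b$.
\end{thmi}

Since $\sv\cdot$ does not increase under degree-one maps, such a map $N\to M$ forces $\log\Delta(M)\lesssim\Delta(N)$. This makes the degree-one case of Liu's theorem quantitative. In dimensions at least $4$ no bound of this kind can hold, as explained in \cite{BF}.

\subsection*{Dehn fillings and presentation length}
Theorem~\ref{gap} comes from a description of $\sv M$ itself. A \emph{Dehn presentation} of $M$ is a triangulated $3$-manifold with toral boundary, together with slopes $(p_j,q_j)$ along which it can be filled to give $M$. Its size is the number of tetrahedra plus $\sum_j\log(|p_j|+|q_j|)$, and $\delta(M)$ denotes the least possible size (Definition~\ref{dehn}). The \emph{length} of a finite group presentation is one plus the number of generators plus the total length of the relators, and $\ell(G)$ denotes the least length of a presentation of $G$.

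\begin{thmi}\label{main}
Every closed oriented $3$-manifold satisfies
\[
\sv M\asymp\delta(M)\asymp\ell(\pi_1(M)).
\]
\end{thmi}

Thus, up to a universal factor, the only advantage of cycles over triangulations is that they perform Dehn fillings at logarithmic cost. The proof also gives explicit formulas.

\begin{cori}\label{formulas}\leavevmode
\begin{enumerate}
\item If $M$ is hyperbolic, then $\sv M\asymp\vol(M)+\sum_\gamma\log(1/\len\gamma)$, where $\gamma$ runs over the primitive closed geodesics of length less than $1$.
\item If $\pi_1(M)$ is finite, then $\sv M\asymp1+\log|\pi_1(M)|$.
\item If $M$ is an aspherical Seifert manifold with underlying base surface $F$, exceptional multiplicities $\alpha_i$ and Euler number $e$, then
\[
\sv M\asymp1+|\chi(F)|+\textstyle\sum_i\log\alpha_i+\log(1+|e|).
\]
\item If $M$ is a torus bundle with Anosov monodromy $A$, then $\sv M\asymp\log|\tr A|$.
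\item If $M\ne S^3$ has prime summands $M_1,\dots,M_r$, then $\sv M\asymp\sum_i\sv{M_i}$.
\end{enumerate}
\end{cori}

Presentation length has been compared with geometry before. Cooper \cite{Cooper} showed that it bounds hyperbolic volume, and White \cite{White} and Agol and Liu \cite{AL} that it bounds the diameter. Two-sided comparisons with volume were obtained for a relative version by Delzant and Potyagailo \cite{DP}, and for a stable version by Yoshida \cite{Yoshida}. Pervova and Petronio \cite{PP} estimated it for abelian groups and for groups of spherical manifolds.

Our lower bound for $\sv M$ builds on the area and determinant estimates of \cite{White,AL}, and on Liu's idea \cite{LiuDeg} of combining them with Poincar\'e--Lefschetz duality. The new point is that each triangle of a cycle can be charged to boundedly many places of the geometric decomposition. We can then control the \emph{product} of all filling and gluing coefficients, with constants that do not depend on the pieces.

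\subsection*{Filling volume and entropy}
Let $S\rtimes_fS^1$ be the mapping torus of an orientation-preserving homeomorphism $f$ of a closed oriented surface $S$. By \cite[Theorem 3]{BF}, the \emph{integral filling volume} of $f$ is
\begin{equation}\label{fv}
\fvz(f)=\lim_{n\to\infty}\frac{\sv{S\rtimes_{f^n}S^1}}n .
\end{equation}
The maps with $\fvz(f)>0$ are classified in \cite[Theorem 4]{BF}. Bertolotti and Had\v ziosmanovi\'c \cite{BH} proved that on tori $\fvz$ is comparable with entropy, and asked whether this holds for pseudo-Anosov maps. Combining Theorem~\ref{main} with results of Dynnikov \cite{Dyn} and Liu \cite{LiuEnt}, we answer their question.

\begin{thmi}\label{entropy}
For every $g\ge2$ there is a constant $C_g$ such that every pseudo-Anosov homeomorphism $f$ of the closed oriented surface of genus $g$, with stretch factor $\lambda(f)$, satisfies
\[
C_g^{-1}\log\lambda(f)\le\fvz(f)\le C_g\log\lambda(f).
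\]
\end{thmi}

\subsection*{Plan of the paper}
Section~\ref{sec:dehn} builds cycles, group presentations and triangulations from Dehn presentations. Sections~\ref{sec:dom} and~\ref{sec:geom} go in the opposite direction. In Section~\ref{sec:proofs} we deduce Theorems~\ref{gap} and~\ref{main} and Corollary~\ref{formulas}, and in Section~\ref{sec:fv} we prove Theorem~\ref{entropy}. We use geometrization and the theory of Seifert manifolds freely; see \cite{AFW,Scott}.

\section{Dehn presentations and efficient cycles}\label{sec:dehn}

For an integer vector or matrix, $|\cdot|$ is the sum of the absolute values of the entries. A \emph{marking} of a torus $T$ is a basis $(a,b)$ of $H_1(T)$, together with a one-vertex triangulation whose edges represent $a$, $b$ and $a+b$.

\begin{defn}\label{dehn}
A \emph{Dehn presentation} of $M$ consists of a compact $3$-manifold $X$, triangulated with $t$ tetrahedra and bounded by $m\ge0$ marked tori, and of primitive vectors $s_1,\dots,s_m\in\Z^2$, such that filling $X$ along the $s_j$ gives $M$. Its \emph{size} is $t+\sum_j\log|s_j|$, and $\delta(M)$ is the least such size. Note that $m\le2t$.
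\end{defn}

\subsection{Constructing Dehn presentations}

\begin{lemma}\label{marking}
Suppose that a boundary torus $T$ of a triangulated $3$-manifold is a simplicial complex with $n$ triangles. By attaching a collar with $\lesssim n$ tetrahedra, we may replace this complex by a marking whose basis is represented by simple edge cycles of the original complex.
\end{lemma}

\begin{proof}
Delete from the $1$-skeleton of $T$ the edges dual to a maximal tree of the dual graph, and then repeatedly delete edges with a free end. What remains is a subdivided theta graph or figure eight $\Gamma$, whose complement is a disc. Give $T\times[0,1]$ the product cell structure defined by the unsubdivided $\Gamma$, and refine $T\times\{0\}$ to the given complex. Coning the other $2$-cells, and then the $3$-cell, produces $\lesssim n$ tetrahedra. Now $T\times\{1\}$ is triangulated in one of two fixed ways, and a fixed further collar leads to a marking by two cycles of $\Gamma$.
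\end{proof}

\begin{lemma}\label{gluing}
Let $X$ be a possibly disconnected $3$-manifold with $t$ tetrahedra and marked toral boundary. If $M$ is obtained by filling some boundary tori along slopes $s_j$ and gluing the others in pairs by matrices $A_i\in GL_2(\Z)$, then
$\delta(M)\lesssim t+\sum_j\log|s_j|+\sum_i\log|A_i|$.
\end{lemma}

\begin{proof}
The Euclidean algorithm writes $A\in GL_2(\Z)$ as a product of shears $\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$ and of matrices from a fixed finite set, in such a way that the number of factors and the sum of the numbers $\log(1+|n|)$ are both $\lesssim\log|A|$. Insert a copy of $T\times[0,1]$ for each factor. A matrix from the finite set is realized by a fixed triangulation. A shear is realized by filling a fixed triangulation of the exterior of $a\times\{1/2\}$ along $(1,\pm n)$.
\end{proof}

\begin{rmk}\label{seifert}
Let $N$ be a compact oriented Seifert manifold with underlying base surface $F$, fibre $h$ and exceptional multiplicities $\alpha_1,\dots,\alpha_r$. On each boundary torus choose a slope meeting $h$ once, and let $e$ be the Euler number of the manifold obtained by filling these slopes. Then $N$ is a filling of a circle bundle over $F$ minus $r+1$ discs, which has a section extending the chosen slopes. The filling slopes are $(\alpha_i,\beta_i)$ with $0<\beta_i<\alpha_i$, and $(1,\beta_0)$ with $|\beta_0|\le|e|+r$. The bundle has a triangulation with $\lesssim1+|\chi(F)|+r$ tetrahedra, marked by section and fibre. So the contribution of $N$ to the bound of Lemma~\ref{gluing} is
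\begin{equation}\label{seifcost}
\lesssim1+|\chi(F)|+\textstyle\sum_i\log\alpha_i+\log(1+|e|).
\end{equation}
We also have $\delta(M_1\#\cdots\#M_r)\lesssim\sum_i\delta(M_i)$, since a bounded subdivision of one tetrahedron provides two disjoint embedded tetrahedra along which to form the sums.
\end{rmk}

\subsection{Filling cycles in the circle}
For integers $u_1,\dots,u_n$, let $[u_1|\cdots|u_n]$ be the projection to $\R/\Z$ of the affine simplex with vertices $0,u_1,u_1+u_2,\dots,u_1+\dots+u_n$. The chain $c(u,v)=[u|v]-[v|u]$ is a cycle. The next lemma extends the doubling argument of \cite[Section 3.1]{BF}; see \cite{BH} for related estimates on tori.

\begin{lemma}\label{circle}
The cycle $c(u,v)$ bounds an integral chain of norm $\lesssim\log(2+|uv|)$.
\end{lemma}

\begin{proof}
Say that two cycles agree \emph{at cost $m$} if their difference bounds an integral chain of norm at most $m$. We have $c(v,u)=-c(u,v)$ and
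\[
\partial\big([u|u'|v]-[u|v|u']+[v|u|u']\big)=c(u,v)+c(u',v)-c(u+u',v),
\]
so $c$ is additive in each variable at cost $3$. We may therefore assume $u,v\ge1$. If $u=2u'+i$ with $i\in\{0,1\}$, then at cost $12$ the cycle $c(u,v)+c(1,w)$ agrees with $c(u',2v)+c(1,w+iv)$. This move preserves $uv+w$. Iterating it, we see that $c(u,v)$ agrees with $c(1,uv)$ at cost $\lesssim1+\log u$.

By Lagrange's theorem, $uv=n_1^2+\dots+n_4^2$ with $n_j\ge0$. Then $c(1,uv)$ agrees with $\sum_jc(1,n_j^2)$ at cost $9$. By the previous paragraph, $c(1,n_j^2)$ agrees with $c(n_j,n_j)=0$ at cost $\lesssim\log(2+n_j)$.
\end{proof}

\begin{prop}\label{upper}
Each of $\sv M$, $\ell(\pi_1(M))$ and $\log\Delta(M)$ is $\lesssim\delta(M)$.
\end{prop}

\begin{proof}
Take a Dehn presentation $X,s_1,\dots,s_m$ of minimal size, with $t$ tetrahedra. Barycentric subdivision gives a relative fundamental cycle of $X$ of norm at most $24t$. On each boundary torus $\R^2/\Z^2$, its boundary is a fixed cycle up to sign. So it agrees at bounded cost with plus or minus the affine cycle
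\[
[(0,0),(1,0),(1,1)]-[(0,0),(0,1),(1,1)].
\]
Inside the $j$-th solid torus, the inclusion of the boundary is homotopic to the linear map onto the core which kills $s_j$. This map takes the affine cycle to $c(u,v)$, where $|u|+|v|=|s_j|$, and the homotopy has cost $6$. By Lemma~\ref{circle}, we can close up the relative cycle using $\lesssim1+\log|s_j|$ simplices in the $j$-th solid torus.

The $2$-skeleton of $X$ gives a presentation of $\pi_1(X)$ of length $\lesssim t$ in which the boundary edges are generators. Each filling adds a relator $a^pb^q$. By introducing generators for the successive squares of $a$ and $b$, we can impose it at the cost of a length $\lesssim1+\log|s_j|$.

Finally, attaching a tetrahedron along the two triangles of a marked torus flips an edge. The subtractive Euclidean algorithm makes $s_j$ an edge after $\lesssim|s_j|$ flips, and then we can attach a fixed triangulated solid torus. Hence $\Delta(M)\lesssim t+\sum_j|s_j|$.
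\end{proof}

\section{Dominating complexes}\label{sec:dom}

The following notion allows us to treat cycles and group presentations together.

\begin{defn}
Let $K$ be a finite connected $2$-complex whose $2$-cells, called \emph{triangles}, are attached along edge loops of length $3$. We say that $K$ \emph{dominates} $M$ if there is an epimorphism $\pi_1(K)\to\pi_1(M)$ such that the image of $H_3(\pi_1(K))\to H_3(\pi_1(M))$ contains the image of $[M]$.
\end{defn}

\begin{lemma}\label{exist}
The manifold $M$ is dominated by a complex with $\lesssim\sv M$ cells, and by a complex with $\lesssim\ell(\pi_1(M))$ cells.
\end{lemma}

\begin{proof}
The simplices of a fundamental cycle and their iterated faces form a $3$-complex mapping to $M$, which we make connected by adding edges. The image of its third homology contains $[M]$. So the map lifts to no proper cover of $M$, i.e.\ it is $\pi_1$-surjective, and the $2$-skeleton dominates $M$. For the second claim, cut the relators of a presentation into triangles. Relators shorter than $3$ are first padded with a new generator $x$, subject to the relator $xxx^{-1}$.
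\end{proof}

The rest of this section and the next one prove the following:

\begin{thm}\label{technical}
If $M$ is irreducible and is dominated by a complex with $k$ triangles, then $\delta(M)\lesssim1+k$.
\end{thm}

\subsection{Connected sums}
The next lemma, which adapts an argument of Delzant \cite{Delzant}, explains why it is enough to consider irreducible manifolds.

\begin{lemma}\label{sum}
Let $M$ be dominated by a complex $K$ with $k$ triangles, and let $M_1,\dots,M_r$ be the irreducible summands of $M$. Then $M_i$ is dominated by a complex with at most $k_i+2$ triangles, where $\sum_ik_i\le k$.
\end{lemma}

\begin{proof}
Write $G=\pi_1(M)$ as the free product of the groups $G_i=\pi_1(M_i)$ and of a free group. Represent the epimorphism by labelling the oriented edges of $K$ with elements of $G$, written in normal form. The three labels around a triangle have trivial product. Hence their normal forms are $uav^{-1}$, $vbw^{-1}$, $wcu^{-1}$, where either $a,b,c$ are absent, or they are syllables in one factor and $abc=1$. Let $k_i$ be the number of triangles for which this factor is $G_i$.

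Define a group $\Gamma_i$ with one generator for each occurrence of a $G_i$-syllable in the label of an edge. Impose a relator of length $2$ for each pair of such syllables cancelling in a triangle, and impose the $k_i$ relators $abc$. Sending each edge to the ordered product of its own generators defines a homomorphism $\pi_1(K)\to\Gamma_i$. Its composition with the natural map $\Gamma_i\to G_i$ is $\pi_1(K)\to G\to G_i$. The last arrow is induced by the degree-one collapse $M\to M_i$, so $\Gamma_i\to G_i$ satisfies the condition in the definition of domination.

The relators of length $2$ can be eliminated by identifying generators, except for those which become of the form $x^2$. Such an $x$ maps to an involution. But $G_i$ has at most one involution, since it is torsion-free or acts freely and orthogonally on $S^3$. So we may pass to the quotient of $\Gamma_i$ in which all these generators are identified. At most one relator $x^2$ is left, and it costs two triangles.
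\end{proof}

\subsection{Torsion in homology}
Until the end of Section~\ref{sec:geom}, $M$ is irreducible, $G=\pi_1(M)$, and $K$ is a dominating complex with $k$ triangles. There are a finite $3$-complex $P$ with $2$-skeleton $K$, a map $\psi\colon P\to M$ and a class $z\in H_3(P)$ such that
\[
\psi_*(z)=[M].
\]
Indeed, the relevant class of $H_3(\pi_1(K))$ is represented by a cycle $z$ after attaching finitely many $3$-cells to $K$. The map $K\to M$ extends over them because $\pi_2(M)=0$. For the same reason $\psi_*(z)-[M]$, which vanishes in $H_3(G)$, comes from $\pi_3(M)$. We correct it by wedging $P$ with a $3$-sphere.

\begin{lemma}\label{torsion}
If $M'\to M$ is a cover of degree $m$, then $|\Tors H_1(M')|\le3^{mk}$.
\end{lemma}

\begin{proof}
In the induced cover $P'$ of $P$, the transfer of $z$ maps to $[M']$. By Poincar\'e duality, $H^2(M')\to H^2(P')$ is injective. Therefore $|\Tors H_1(M')|\le|\Tors H_1(P')|$. The latter number divides a non-zero minor of the matrix of $\partial\colon C_2(P')\to C_1(P')$, which has $mk$ columns of $\ell^1$-norm at most $3$.
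\end{proof}

If $M$ is an aspherical Seifert manifold with Euler number $e\ne0$, let $M'$ be $M$ or its double cover with orientable base. The torsion of $H_1(M')$ has order $|e(M')|$ times the product of the multiplicities, which is at least $|e|$. So every aspherical Seifert manifold satisfies
\begin{equation}\label{euler}
\log(1+|e|)\lesssim1+k.
\end{equation}

\begin{prop}\label{small}
Theorem~\ref{technical} holds for spherical, Euclidean, Nil and Sol manifolds.
\end{prop}

\begin{proof}
Euclidean and Nil manifolds fibre over finitely many orbifolds, so \eqref{seifcost} and \eqref{euler} apply.

If $G$ is finite, it has a cyclic subgroup of index at most $60$, and Lemma~\ref{torsion} gives $\log|G|\lesssim1+k$. If $M$ is a lens space or $S^3$, it is a filling of a fixed solid torus along a slope $s$ with $|s|\lesssim|G|$. Otherwise it fibres over $S^2(\alpha_1,\alpha_2,\alpha_3)$, with $\alpha_i\le|G|$ and $|e|\alpha_1\alpha_2\alpha_3=|H_1(M)|\le|G|$. In both cases $\delta(M)\lesssim1+\log|G|$.

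If $M$ is a torus bundle with Anosov monodromy $A$, then $|\Tors H_1(M)|=|\tr A-2|$, so $\log|\tr A|\lesssim1+k$. Up to sign, $A$ is conjugate to a matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with non-negative entries. Since $bc=ad-1\ge1$, these are at most $(\tr A)^2$. Lemma~\ref{gluing} gives $\delta(M)\lesssim\log|\tr A|$.

Every other Sol manifold is the union of two twisted $I$-bundles over the Klein bottle. Mark their boundaries by eigenvectors of the covering involution, and let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be the gluing matrix. A double cover of $M$ is an Anosov torus bundle whose monodromy has trace $\pm2(ad+bc)$. Hence $ad$ and $bc$, which differ by $1$, are non-zero and have the same sign. So the trace bounds all four entries, and Lemmas~\ref{torsion} and~\ref{gluing} conclude.
\end{proof}

\subsection{Relative cycles with small coefficients}
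We need a variant of the determinant estimates of \cite{White,AL}.

\begin{lemma}\label{linear}
Let $L$ be a matrix each of whose columns is written as a sum of at most three signed standard basis vectors $\pm e_i$. If at most $\tau$ columns have three terms, then $\ker L$ is spanned over $\Q$ by integer vectors with entries of absolute value at most $2\cdot9^\tau$.
\end{lemma}

\begin{proof}
We form a matrix $L'$ with one row $[u]$ for each $u\in\{\pm e_i\}$, and two columns $l^+,l^-$ for each column $l$ of $L$. If $l=u+v$ has two terms, set $l^+=[u]-[-v]$ and $l^-=[-u]-[v]$. For every other column $l=\sum u$, set $l^\pm=\sum[\pm u]$. The linear map $[u]\mapsto u$ takes $l^\pm$ to $\pm l$, and the linear map $e_i\mapsto[e_i]-[-e_i]$ takes $l$ to $l^+-l^-$. Thus $(y^+,y^-)\mapsto y^+-y^-$ maps $\ker L'$ to $\ker L$. It is onto over $\Q$, because $(x,-x)\in\ker L'$ for every $x\in\ker L$.

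A matrix whose columns have at most one entry $1$, at most one entry $-1$, and no other non-zero entries is totally unimodular. Expanding the at most $2\tau$ three-term columns of $L'$ by multilinearity, we see that its minors have absolute value at most $3^{2\tau}$. By Cramer's rule, $\ker L'$ is spanned by vectors whose non-zero entries are minors up to sign.
\end{proof}

Suppose now that $M$ is aspherical. Let $\wt P$ be the pull-back to $P$ of the universal cover $\wt M$. We say that a cell of $\wt P$ meets a subset of $\wt M$ if its image does. A \emph{region} is a contractible open set $R\subseteq\wt M$, together with a subgroup $H<G$ preserving it, such that $R/H$ is the interior of a compact submanifold $W$ of $Y=\wt M/H$. A triangle of $\wt P$ is \emph{full} for $R$ if each of its three sides meets $R$. Let $\tau_R$ be the number of $H$-orbits of full triangles.

\begin{prop}\label{span}
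The space $H_2(W,\partial W;\Q)\cong H_2(Y,Y\setminus\operatorname{int}W;\Q)$ is spanned by the classes of relative cycles $\psi_*(\sum x_\sigma\sigma)$, where $\sigma$ runs over finitely many triangles of $\wt P/H$ and the $x_\sigma$ are integers with $|x_\sigma|\le2\cdot9^{\tau_R}$.
\end{prop}

\begin{proof}
The lift $\psi\colon\wt P/H\to Y$ is proper, so finitely many cells meet $\operatorname{int}W$. Let $L$ be the submatrix of the cellular boundary matrix given by the triangles and the edges that meet $\operatorname{int}W$. Every $x\in\ker L$ defines a relative cycle, and the columns with three terms correspond to the full triangles. By Lemma~\ref{linear}, it suffices to show that every class $\zeta\in H_2(W,\partial W)$ comes from $\ker L$.

The inclusion $W\to Y$ is a homotopy equivalence, since $R$ and $\wt M$ are contractible. So $\zeta$ is dual to the restriction of a class $\xi\in H^1(Y)$. The sum of all the lifts of $z$ is a locally finite class $z_H$ of $\wt P/H$ with $\psi_*(z_H)=[Y]$. Represent $\psi^*\xi\cap z_H$ by a locally finite cellular $2$-cycle. Its image under $\psi$ represents $\xi\cap[Y]$, which restricts to $\zeta$. Discarding the triangles that miss $\operatorname{int}W$ leaves an element of $\ker L$ representing $\zeta$.
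\end{proof}

\section{The geometric decomposition}\label{sec:geom}

By Proposition~\ref{small}, we may assume that $M$ is not spherical, Euclidean, Nil or Sol. Then $M$ is aspherical and has a geometric decomposition along a possibly empty family $\mathcal S$ of disjoint incompressible tori and one-sided Klein bottles. Each component $N$ of $M\setminus\mathcal S$, called a \emph{piece}, has a projection $N\to O$. Either $O=N$ is a hyperbolic $3$-manifold of finite volume, or the projection is a Seifert fibration over a hyperbolic $2$-orbifold of finite area.

The preimage of $\mathcal S$ in $\wt M$ consists of planes, called \emph{walls}. They cut $\wt M$ into open \emph{chambers}, and the dual graph is a tree. Each chamber $Q$ has a projection $p_Q\colon Q\to\Hy^n$, with $n=3$ or $n=2$, and the walls of $Q$ correspond to the parabolic points. We choose $\mathcal S$ minimal, so that two Seifert chambers induce distinct fibre slopes on a common wall.

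\subsection{Thin sets and thick parts}
Fix a Margulis constant $\varepsilon$ for discrete groups of isometries of $\Hy^2$ and $\Hy^3$. For every chamber we define a family of open convex subsets of $\Hy^n$, which we call \emph{thin sets}.
\begin{itemize}
\item If $n=3$, take the components of the preimage of the $\varepsilon$-thin part of $N$ that are horoballs, or tubes of radius at least $3$, and shrink each of them by $1$.
\item If $n=2$, consider each parabolic point, and each lift of a cone point of order $\alpha\ge3$. Take the horoball or disc whose points are moved less than $\varepsilon$ by a primitive parabolic element, or by the rotation of angle $2\pi/\alpha$, fixing that point.
\end{itemize}
The thin sets of a chamber are disjoint, by the Margulis lemma. The radius $r$ of a thin disc satisfies $\sinh r\,\sin(\pi/\alpha)=\sinh(\varepsilon/2)$, so $\alpha\lesssim\sinh r$.

The \emph{thick part} of a hyperbolic piece is the complement of the images of the thin sets. The next lemma is the J\o rgensen--Thurston theorem (see \cite{KR} and \cite{LiuEnt}). We include a proof because we need control on the boundary.

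\begin{lemma}\label{thick}
Let $X$ be the thick part of a hyperbolic piece $N$. The injectivity radius of $N$ is $\gtrsim1$ within distance $1$ of $X$, and the flat tori of $\partial X$ have systole $\gtrsim1$. Moreover, $X$ has a simplicial triangulation with $\lesssim\vol(N)$ tetrahedra whose boundary edges have length at most $1$.
\end{lemma}

\begin{proof}
Let $x\in\Hy^3$ project within distance $1$ of $X$. Then $x$ is within distance $4$ of a point $y$ projecting to the $\varepsilon$-thick part. If a deck transformation $g\ne1$ moves $x$ by $d<1$, the points $g^jy$ with $0\le j\le1/d$ are $\varepsilon$-separated and lie within distance $9$ of $y$. So $d\gtrsim1$. The bound on the systole follows, since meridians have length at least $2\pi\sinh2$.

Fix a universal $\eta>0$ much smaller than this injectivity radius, and a maximal $\eta$-separated subset of $\partial X$. For each thin set $B$, let $B'$ be the intersection of the half-spaces that contain $B$ and are tangent to it at lifts of these points. The principal curvatures of $\partial B$ lie between $\tanh2$ and $\coth2$. Hence, for small $\eta$, the convex polyhedron $B'$ lies in the $\frac14$-neighbourhood of $B$. Also, a tangent plane meets the $\frac12$-neighbourhood of $B$ only at bounded distance from its point of tangency. Let $X'$ be obtained from $N$ by removing the images of the interiors of the $B'$. Moving along the normals to $\partial X$ gives a homeomorphism $X'\to X$ which does not increase lengths on the boundary.

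Take the Voronoi decomposition of a maximal $\eta$-separated subset of $N$. The cells meeting $X'$ are convex polyhedra of diameter at most $2\eta$ with boundedly many faces, and there are $\lesssim\vol(N)$ of them. A lift of such a cell meets at most one $B'$, and boundedly many of its defining planes. Cut the cell along these planes and discard the part in $B'$. This divides $X'$ into $\lesssim\vol(N)$ small convex polyhedra, each having boundedly many faces and boundedly many neighbours. Subdivide the faces so that they match, triangulate them, and cone each polyhedron.
\end{proof}

\subsection{Straightening the edges}
Extend $p_Q$ to $\wt M$ by sending each wall of $Q$, and everything beyond it, to the corresponding parabolic point. After a homotopy we may assume that $\psi$ is piecewise smooth, sends the vertices outside $\mathcal S$, and has the following property. An edge of $\wt P$ with endpoints mapped to $x,y$ meets only the chambers and walls along the geodesic of the dual tree from $x$ to $y$, and in each such chamber $Q$ it projects onto the geodesic from $p_Q(x)$ to $p_Q(y)$. This is possible because $\wt M$ is contractible and $G$ acts freely on the edges.

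For a triangle $\sigma$ of $\wt P$, let $Q_\sigma$ be the median, in the dual tree, of the chambers containing its vertices. All three sides of $\sigma$ pass through $Q_\sigma$. They project to the sides of a geodesic triangle $D_\sigma\subset\Hy^n$, which may be degenerate or have ideal vertices, and has area at most $\pi$.

\begin{lemma}\label{stokes}
Let $Q$ be a chamber, and let $\omega_0$ be a closed $2$-form on $\Hy^n$ vanishing on some horoball at each parabolic point. Let $\omega$ be $p_Q^*\omega_0$ on $Q$ and zero elsewhere. Then $\int_\sigma\omega=\int_{D_\sigma}\omega_0$ if $Q=Q_\sigma$, and $\int_\sigma\omega=0$ otherwise.
\end{lemma}

\begin{proof}
Write $\omega_0=d\beta$. The form $\beta$ is exact on each of the horoballs, which we may take inside the thin ones. After subtracting an exact form, $\beta$ vanishes on smaller horoballs. Then $p_Q^*\beta$ extends by zero to a primitive of $\omega$, and we apply Stokes' theorem. If $Q\ne Q_\sigma$, two vertices lie beyond the same wall of $Q$. So one side misses $Q$, and the contributions of the other two cancel.
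\end{proof}

The following is a version of Cooper's inequality \cite{Cooper}.

\begin{lemma}\label{volume}
The sum over all pieces of the volume or area of $O$ is at most $\pi k$.
\end{lemma}

\begin{proof}
Fix a piece $N$, and let $Z\subseteq O$ be the union of the images of the $D_\sigma$ such that $Q_\sigma$ lies over $N$. This is a closed set. Each triangle of $K$ contributes to one piece only, so it suffices to bound the volume or area of $O$ by the area of $Z$.

No smooth knot in $N$ that is essential in $N$ can project into $O\setminus Z$ either as itself (if $n=3$) or as a regular fibre (if $n=2$). Otherwise, a lift of a thin tubular neighbourhood of it, saturated if $n=2$, is a region with $H\cong\Z$ and $W$ a solid torus. It supports a Thom form, pulled back from $\Hy^n$, which has integral $1$ on a meridian disc. By Lemma~\ref{stokes} this form has integral zero on every triangle, contradicting Proposition~\ref{span}.

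If $n=2$, it follows that $Z=O$. If $n=3$, it follows that every component of $N\setminus Z$ lifts to a polyhedral domain of finite volume in $\Hy^3$. The volume of such a domain is at most half the area of its boundary, by the divergence theorem applied to the gradient of a Busemann function. Since $Z$ has two sides, summing over the components gives $\vol(N)\le\operatorname{area}(Z)$.
\end{proof}

For a hyperbolic $2$-orbifold with compact underlying surface $F$ and $r$ cone points, the Gauss--Bonnet formula and the universal lower bound on the area give $1+|\chi(F)|+r\lesssim\operatorname{area}(O)$. Together with Lemmas~\ref{thick} and~\ref{volume}, this shows that all of the following are $\lesssim k$: the number of pieces, of surfaces in $\mathcal S$, of tubes and of exceptional fibres; the sum of the $|\chi(F)|$; and the number of tetrahedra in the thick parts.

\subsection{Charging triangles to regions}
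From now on we only consider regions $R$ of the following three types. Each has some distinguished thin sets, called its \emph{windows}.
\begin{itemize}
\item[(a)] $R=p_Q^{-1}(B)$, where $B$ is a thin tube or disc. The group $H$ is the stabilizer of $R$, so $W$ is a solid torus. The window is $B$.
\item[(b)] $R$ is the union of a wall and of its two collars lying over the thin horoballs $B,B'$ of the adjacent chambers. The group $H\cong\Z^2$ consists of the elements preserving the wall and its sides, so $W$ is a thickened torus. The windows are $B$ and $B'$.
\item[(c)] $R$ is the union of a Seifert chamber $Q$, having at least one wall, and of the regions of type (b) of all its walls. The group $H$ consists of the elements preserving $Q$ and the orientation of $\Hy^2$. So $W$ is a copy of the compact piece, or of its double cover with orientable base. The windows are the thin horoballs of the \emph{neighbouring} chambers at the walls of $Q$.
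\end{itemize}
In each case $H$ has index at most $2$ in the stabilizer of $R$. A region has at most one window in each chamber, and a thin set is a window of at most two regions.

Let $\mu_R$ be the sum, over the $H$-orbits of triangles $\sigma$, of the area of the intersection of $D_\sigma$ with the window of $R$ in $Q_\sigma$, if there is one. Set
\[
\Lambda_R=2\cdot9^{\tau_R}(1+\mu_R).
\]

\begin{prop}\label{charge}
Summing over representatives of the $G$-orbits of regions, we have $\sum_R\log\Lambda_R\lesssim k$.
\end{prop}

\begin{proof}
We first show that a triangle $\sigma$ is full for at most three regions. Let $R$ be such a region, and put $Q=Q_\sigma$. Each component of $\wt M\setminus Q$ contains at most one vertex of $\sigma$, and is therefore missed by the opposite side. Since $R$ is connected, it must meet $Q$.

Suppose that $R$ is not the region of type (c) of $Q$. Then $R\cap Q$ is the preimage of a window $B$. Either this is all of $R$, or $B$ is a horoball and the rest of $R$ lies on or beyond its wall. Every side of $\sigma$ passes through $Q$, so a side that reaches this wall crosses the collar over $B$. Hence $B$ meets all three sides of $D_\sigma$.

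At most one thin set can do so. Indeed, two disjoint open convex sets are separated by a hyperplane in the Klein model. If both met every side, the three vertices of $D_\sigma$ would lie pairwise on opposite sides of this hyperplane, which is impossible. This proves the bound of three.

Now fix one lift $\sigma$ of each triangle of $K$. The $H$-orbits of lifts correspond to the cosets $Hg$, and the position of $g\sigma$ with respect to $R$ is that of $\sigma$ with respect to $g^{-1}R$. Each translate of $R$ arises from at most two cosets. Hence $\sum_R\tau_R\le6k$. Similarly, since the thin sets of $Q_\sigma$ are disjoint and each is a window at most twice, $\sum_R\mu_R\le4\pi k$. There are $\lesssim k$ orbits of regions, and the result follows.
\end{proof}

Let $B$ be a thin horoball, and let $x$ belong to the group $\Z^2$ of its wall. We denote by $q_B(x)$ the Euclidean length of the translation that $x$ induces on $\partial B$. If $n=3$, this extends to a norm which is $\gtrsim1$ on non-zero lattice vectors, by Lemma~\ref{thick}. If $n=2$, then $q_B(x)=2\sinh(\varepsilon/2)\,|x\cdot h|$, where $h$ is the fibre and the dot denotes the intersection number. Since fibres do not match across a wall, in every case
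\[
q=q_B+q_{B'}
\]
is a norm which is $\gtrsim1$ on non-zero lattice vectors.

\begin{lemma}\label{local}
According to the type of $R$, the following holds.
\begin{itemize}
\item[(a)] The radius $r$ of the window satisfies $\sinh r\lesssim\Lambda_R$.
\item[(b)] There are independent $w_1,w_2\in H$ with $q(w_i)\le2\Lambda_R$.
\item[(c)] There is $\zeta\in H_2(W,\partial W)$ with $\zeta\cdot h\ne0$ such that, for each boundary torus $T_j$ of $W$, the component $x_j\in H_1(T_j)$ of $\partial\zeta$ satisfies $q_{B_j}(x_j)\le\Lambda_R$. Here $B_j$ is a window corresponding to $T_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta$ be one of the classes given by Proposition~\ref{span}. Let $\omega_0$ be a closed $2$-form of pointwise norm at most $1$ supported in a window $B$. Assume that it is invariant under the stabilizer of $B$ in $H$, with compact support in the quotient. The $H$-translates of its pull-back define a compactly supported closed form $\omega$ on $\operatorname{int}W$, and Lemma~\ref{stokes} gives
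\[
|\langle\omega,\zeta\rangle|\le2\cdot9^{\tau_R}\mu_R\le\Lambda_R.
\]
Below, $\phi$ is a cut-off function with values in $[0,1]$, which we let increase to $1$.

In case (a), take $\omega_0=\phi(\rho)\sinh\rho\,d\rho\wedge d\theta$ in cylindrical or polar coordinates. Some $\zeta$ is a non-zero integer multiple of the meridian disc, so $2\pi(\cosh r-1)\le\Lambda_R$.

If $B$ is a horoball, write it as $\{y>1\}$ in the upper half-space. Take $\omega_0=\phi(y)\,y^{-2}\,dy\wedge d\nu$, where $\nu$ is any linear function of norm $1$ of the horizontal coordinates. Let $x$ be the component of $\partial\zeta$ on the torus corresponding to $B$. Then $|\langle\omega,\zeta\rangle|$ tends to $|\nu(x)|$, where $x$ is viewed as a translation of $\partial B$. Hence $q_B(x)\le\Lambda_R$.

In case (b) we have $H_2(W,\partial W)\cong H$, and we apply this to both windows and to two independent classes $\zeta$. In case (c) the fibre $h$ is non-zero in $H_1(W;\Q)$, so by duality one of the spanning classes has $\zeta\cdot h\ne0$.
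\end{proof}

\subsection{Proof of Theorem~\ref{technical}}
Cut $M$ along the tori of $\mathcal S$ and along the boundaries of regular neighbourhoods of its Klein bottles. Triangulate and mark the thick parts using Lemmas~\ref{thick} and~\ref{marking}. If a boundary torus $T$ of a thick part has $n_T$ triangles, then its marking consists of classes of length $\lesssim n_T$, and $\sum_Tn_T\lesssim k$. Triangulate the neighbourhoods of the Klein bottles in a fixed way, marked by eigenvectors of the covering involution. Describe the Seifert pieces as in Remark~\ref{seifert}, using the boundary slopes chosen in Step~\ref{st:glue} below.

By Lemma~\ref{gluing}, \eqref{seifcost} and the bounds following Lemma~\ref{volume}, it remains to estimate the meridians of the tubes, the multiplicities, the gluing matrices and the Euler numbers. We will use the following consequence of Minkowski's theorem. If a norm $q$ on $\R^2$ is $\gtrsim1$ on $\Z^2\setminus\{0\}$, then its unit ball has area $\lesssim1$. The ball contains $\pm x/q(x)$ and $\pm y/q(y)$, so
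\begin{equation}\label{mink}
|x\cdot y|\lesssim q(x)\,q(y).
\end{equation}
Recall that the coordinates of a vector in a basis of $\Z^2$ are, up to sign and order, its intersection numbers with the basis.

\begin{step}[Tubes and exceptional fibres]\label{st:tube}
Let $R$ be of type (a). If its window is a tube with boundary torus $T$, the meridian has length $2\pi\sinh r$. By \eqref{mink} and Lemma~\ref{local}, its coordinates are $\lesssim n_T\sinh r\lesssim n_T\Lambda_R$. If the window is a disc, the corresponding multiplicity is $\lesssim\sinh r\lesssim\Lambda_R$. The remaining multiplicities are equal to $2$.
\end{step}

\begin{step}[Gluing matrices]\label{st:glue}
Let $R$ be of type (b), and let $w_1,w_2$ be as in Lemma~\ref{local}. Let $a$ be a primitive vector parallel to $w_1$. Complete it to a basis $(a,b)$ of $H$ such that $w_2=mb+m'a$ with $|m'|\le|m|$. Then $q(a),q(b)\le4\Lambda_R$. We bound, in this basis, the coordinates of the marking on each side of the gluing torus.

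On the side of a thick part they are $\lesssim n_T\Lambda_R$, by \eqref{mink} applied to $q_B$. On a Seifert side, $|h\cdot a|\lesssim q_B(a)$ and $|h\cdot b|\lesssim q_B(b)$, so $h$ has coordinates $\lesssim\Lambda_R$. We choose the boundary slope $s$ so that $(s,h)$ is a basis and $s$ also has coordinates $\lesssim\Lambda_R$. In particular,
\begin{equation}\label{framing}
q(s)\lesssim\Lambda_R^2 .
\end{equation}
On the side of a Klein bottle, the covering involution $\iota$ of $H$ exchanges $q_B$ and $q_{B'}$, so it preserves $q$. Each of its primitive eigenvectors divides a non-zero vector among $a\pm\iota a$ and $b\pm\iota b$. So it has norm at most $8\Lambda_R$, and coordinates $\lesssim\Lambda_R^2$ by \eqref{mink}.

Therefore the gluing matrix $A$ satisfies $\log|A|\lesssim\log\Lambda_R+\sum\log n_T$, where the sum is over the at most two sides that belong to thick parts.
\end{step}

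\begin{step}[Euler numbers]
If $M$ is itself Seifert, we use \eqref{euler}. Otherwise, let $R$ be of type (c), and let $e$ be the Euler number of the piece with respect to the slopes just chosen. Lift these slopes to classes $s_j$ on the boundary tori $T_j$ of $W$, oriented so that $s_j\cdot h=1$. In $H_1(W;\Q)$ we have $\sum_js_j=\pm\hat e\,h$, where $\hat e$ is $e$ or $2e$.

The boundary of the class $\zeta$ of Lemma~\ref{local} has components $x_j=ds_j+m_jh$, where $d=\pm\zeta\cdot h\ne0$ does not depend on $j$. Since $\sum_jx_j=0$ and $h\ne0$ in $H_1(W;\Q)$, we get $|e|\le\sum_j|m_j/d|$. Let $R_j$ be the region of type (b) corresponding to $T_j$. We have $q_{B_j}(h)=q(h)\gtrsim1$, so \eqref{framing} gives
\[
|m_j/d|\lesssim q_{B_j}(x_j)+q_{B_j}(s_j)\lesssim\Lambda_R+\Lambda_{R_j}^2 .
\]
Hence $\log(1+|e|)\lesssim\log\Lambda_R+\sum_j\log\Lambda_{R_j}$. As the piece varies, each surface of $\mathcal S$ appears at most four times in these sums.
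\end{step}

Adding up the three steps and using Proposition~\ref{charge}, we conclude that
\[
\delta(M)\lesssim1+k+\sum_T\log n_T+\sum_R\log\Lambda_R\lesssim1+k. \tag*{\qed}
\]

\section{Complexity versus integral simplicial volume}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $K$ be a complex with $m$ cells dominating $M$, and let $M_1,\dots,M_r$ be the prime summands of $M$ (we may assume $M\ne S^3$). By Grushko's theorem $r\le m$. Lemma~\ref{sum} and Theorem~\ref{technical} bound the irreducible summands, and the others are copies of $S^1\times S^2$. With Remark~\ref{seifert}, we get
\begin{equation}\label{additive}
\delta(M)\lesssim\textstyle\sum_i\delta(M_i)\lesssim r+m\lesssim m.
\end{equation}
By Lemma~\ref{exist}, $\delta(M)\lesssim\sv M$ and $\delta(M)\lesssim\ell(\pi_1(M))$. Proposition~\ref{upper} gives the reverse inequalities.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{formulas}]
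Take $K$ with $\lesssim\sv M$ cells, and recall that $\sv M\lesssim\delta(M)$. Item (5) follows from \eqref{additive}. Both inequalities in (2) and in (4) appear in the proof of Proposition~\ref{small}. In (3), the upper bound is \eqref{seifcost}. The lower bound follows from \eqref{euler} and, if the base is hyperbolic, from Lemma~\ref{volume}, Step~\ref{st:tube} and Proposition~\ref{charge}.

For (1), let $r_j$ be the radii of the thin tubes and $l_j$ the lengths of their cores. Step~\ref{st:tube} gives $\delta(M)\lesssim\vol(M)+\sum_jr_j$. Lemmas~\ref{volume} and~\ref{local} and Proposition~\ref{charge} give $\vol(M)+\sum_jr_j\lesssim\sv M$. The boundary of the $j$-th tube has area $2\pi l_j\sinh r_j\cosh r_j$. This area is $\gtrsim1$, and it is $\lesssim$ the volume $\pi l_j\sinh^2r_j$ of the tube. Taking logarithms and summing, we obtain
\[
\vol(M)+\textstyle\sum_jr_j\asymp\vol(M)+\sum_j\log(1/l_j).
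\]
Every other primitive closed geodesic shorter than $1$ meets the thick part, so it has length $\gtrsim1$. There are $\lesssim\vol(M)$ of these. Indeed, the thick part is covered by $\lesssim\vol(M)$ balls of radius $1$ centred in it, and boundedly many deck transformations move a lift of a centre by at most $3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Proposition~\ref{upper} and Theorem~\ref{main} give $\log\Delta(M)\lesssim\delta(M)\lesssim\sv M$.

Lackenby and Purcell \cite{LP} proved that, for coprime $0<q<p$, we have $\Delta(L(p,q))\asymp\sum_ia_i$, where $[a_0,\dots,a_n]$ is the continued fraction of $p/q$ with positive terms. Given $a\le b\le2^a$, let $p/q=[b+1,2,\dots,2]$, with $a$ terms equal to $2$. Then $\Delta(L(p,q))\asymp b+1+2a\asymp b$. Since $(b+1)2^a\le p\le(b+2)3^a$, Corollary~\ref{formulas}(2) gives $\sv{L(p,q)}\asymp\log p\asymp a$.
\end{proof}

\section{The filling volume of pseudo-Anosov maps}\label{sec:fv}

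This section proves Theorem~\ref{entropy}. Let $S$ have genus $g\ge2$, let $f$ be pseudo-Anosov with stretch factor $\lambda$, and put $M_n=S\rtimes_{f^n}S^1$. By \eqref{fv}, we are free to replace $f$ by a power.

\subsection{The upper bound}
Fix a point $*\in S$ and a triangulation $\mathcal T$ of $S$ whose only vertex is $*$. Fix also a finite set $\mathcal A$ of Dehn twists which generates the mapping class group of $(S,*)$ and contains a conjugate of every Dehn twist. Dynnikov \cite{Dyn} proved that there is a constant $C$ such that every mapping class $\varphi$ of $(S,*)$ is a product $a_1^{n_1}\cdots a_m^{n_m}$, with $a_j\in\mathcal A$ and $n_j\neq0$, for which
\[
\textstyle\sum_j\log(1+|n_j|)\le C\log\big(2+i(\mathcal T,\varphi(\mathcal T))\big).
\]
Here $i$ is the total geometric intersection number of the edges. (In his terminology, zipped word length is comparable with matrix complexity.) All these choices depend only on $g$.

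The mapping torus of such a product is obtained by stacking $m$ copies of $S\times[0,1]$, each with the curve of $a_j$ drilled out and refilled along $(1,\pm n_j)$. These blocks come from a finite list. So the mapping torus has $\delta\le C_g(1+\sum_j\log(1+|n_j|))$.

After taking a power and conjugating, we may assume that the pseudo-Anosov map $f$ fixes $*$. It stretches lengths in its singular flat metric by at most $\lambda$. Representing the edges of $\mathcal T$ by piecewise straight arcs, we get $i(\mathcal T,f^n(\mathcal T))\le c\lambda^n$, with $c$ independent of $n$. Proposition~\ref{upper} and \eqref{fv} now give $\fvz(f)\le C_g\log\lambda$.

\subsection{The lower bound}
We follow Liu's strategy \cite{LiuEnt} of bounding entropy by counting Heegaard Floer generators. We use two standard facts about $\widehat{HF}$ \cite{OS}. First, if $b_1(M)=0$, every Heegaard diagram is admissible. So $\rk\widehat{HF}(M)$ is at most the product, over the $\beta$-curves, of the number of their intersection points with the $\alpha$-curves. Second, by the surgery exact triangle, if three slopes on a knot exterior meet pairwise once, the rank of $\widehat{HF}$ of each filling is at most the sum of the other two.

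\begin{lemma}\label{floer}
For every $b$ there is a constant $c_b$ such that $\rk\widehat{HF}(M)\le2^{c_b\delta(M)}$ whenever $b_1(M)=b$.
\end{lemma}

\begin{proof}
Take a minimal Dehn presentation $X,s_1,\dots,s_m$, with $t$ tetrahedra, and argue by induction on $b$.

Let $b=0$. The triangulation gives a handle decomposition of $M$ with one $0$-handle for each vertex, one $1$-handle for each edge, and one $2$-handle for each triangle and for each meridian disc of a filling. The $2$-handle of a triangle runs three times over $1$-handles, and that of $s_j$ runs $|s_j|$ times over them. Cancelling the superfluous $0$- and $3$-handles does not increase these numbers, and leaves a Heegaard diagram. Hence $\rk\widehat{HF}(M)\le3^{4t}\prod_j|s_j|$.

Let $b>0$. The dual graph of the triangulation generates $H_1(M)$, so it contains a simple cycle of infinite order in $H_1(M)$. After boundedly many barycentric subdivisions, the exterior of this knot in $X$ is a subcomplex with $\lesssim t$ tetrahedra, and its meridian $u$ is a simple edge cycle. Restore the old markings by fixed collars, and mark the new torus by Lemma~\ref{marking}. Then $u$ has coordinates $\lesssim t$, and so does some $v$ with $u\cdot v=1$. The two surgeries on $M$ along $v$ and $u+v$ therefore have $\delta\lesssim\delta(M)$. Both have first Betti number $b-1$, because the knot has infinite order in homology. The exact triangle completes the induction.
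\end{proof}

Suppose first that $g\ge3$. Then the Nielsen number of $f^n$ satisfies $N(f^n)\le2\rk\widehat{HF}(M_n)$. This is shown in \cite{LiuEnt}, where it is deduced from the relation between fixed points and the next-to-top summand of Heegaard Floer homology. It is classical that $\frac1n\log N(f^n)$ tends to $\log\lambda$ (see \cite[Section 2.2]{LiuEnt}). Since $b_1(M_n)\le2g+1$, Lemma~\ref{floer} and Theorem~\ref{main} give
\[
\log\lambda=\lim_{n\to\infty}\frac{\log N(f^n)}n\le C_g\lim_{n\to\infty}\frac{\sv{M_n}}n=C_g\,\fvz(f).
\]
If $g=2$, a power of $f$ lifts to a connected double cover of $S$, which has genus $3$. Lifting preserves the stretch factor, and it at most doubles the integral simplicial volume of the mapping tori. The previous case applies, and Theorem~\ref{entropy} is proved.\qed

\end{document}
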